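\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark} \newtheorem*{remark}{Remark}
\theoremstyle{remark} \newtheorem*{example}{Example}
\theoremstyle{remark} \newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mk}{\mathfrak{m}}
\newcommand{\alt}{\mathrm{alt}}

\title[Lehmer's conjecture for solvable numbers]{Lehmer's conjecture for numbers solvable by radicals, and the Galois groups of numbers of small height}
\author{Claude}
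\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehmer's conjecture predicts that the Mahler measure of a nonzero algebraic number, other than a root of unity, is bounded away from $1$. We prove this, with an explicit constant, for all numbers solvable by radicals. For these numbers we also prove the relative form of the conjecture over $\Qab$. More generally, suppose that $\alpha$ is not a root of unity, has degree $n$, and has no two conjugates whose quotient is a root of unity. We show that its Weil height is $\gg_\epsilon n^{-\epsilon}/a$, where $a$ is the largest degree of an alternating composition factor of its Galois group. This is optimal up to the factor $n^{-\epsilon}$. It follows that the degree in Dobrowolski's bound may be replaced by $a$, and that an irreducible polynomial of large prime degree $n$ with coefficients at most $\exp(n^{1-\epsilon})$ is either a binomial or has Galois group $A_n$ or $S_n$.
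\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a nonzero algebraic number of degree $n$, with minimal polynomial $a_0\prod_{i=1}^n (x-\alpha_i)$ over $\mathbb{Z}$, and let
\[
	M(\alpha) := |a_0| \prod_{i=1}^n \max\{1,|\alpha_i|\}, \qquad h(\alpha) := \frac{\log M(\alpha)}{n}
\]
be its Mahler measure and its Weil height. Lehmer's conjecture, which originates in \cite{Lehmer}, asserts that $M(\alpha) \geq 1+c$ for an absolute constant $c>0$ unless $\alpha$ is a root of unity. It is known for nonreciprocal numbers \cite{Smyth}. In general there is Dobrowolski's bound $\log M(\alpha) \gg (\log\log n/\log n)^3$ \cite{Dobrowolski}.

The conjecture is also known when the Galois group of $\alpha$, by which we mean that of its minimal polynomial, is small. Amoroso and Dvornicich \cite{AmorosoDvornicich} proved that $h(\alpha) \gg 1$ if this group is abelian, and Amoroso and Zannier \cite{AZ-uniform} treated dihedral extensions. Amoroso and David \cite{AmorosoDavid} proved the conjecture when $\Q(\alpha)/\Q$ is Galois, and more generally when the order of the Galois group is at most a fixed power of $n$. In the Galois case, Amoroso and Masser \cite{AmorosoMasser} obtained the much stronger bound $h(\alpha) \gg_\epsilon n^{-\epsilon}$.

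In this paper, we show that the order of the Galois group can be dispensed with, and that only its alternating composition factors matter. We begin with solvable groups, whose order may be exponential in $n$.

\begin{theorem}\label{thm:solvable-intro}
	Let $\alpha \neq 0$ be an algebraic number that is solvable by radicals and is not a root of unity. Then $M(\alpha) > 1 + 7 \cdot 10^{-11}$.
\end{theorem}

The relative form of Lehmer's conjecture replaces the degree of $\alpha$ over $\Q$ by its degree over the maximal abelian extension $\Qab$. Amoroso and Zannier \cite{AZ-relative} proved it up to a power of a logarithm. For solvable numbers, we remove the logarithm.

\begin{theorem}\label{thm:relative-intro}
	There is an absolute constant $c>0$ such that every $\alpha$ as in Theorem \ref{thm:solvable-intro} satisfies $h(\alpha) \geq c/[\Qab(\alpha):\Qab]$.
\end{theorem}

The numbers $2^{1/n}$ show that both theorems are optimal apart from the constants. Our general result says that, in the absence of large alternating groups, extracting roots is the only way to come close to these bounds. To state it, we call $\alpha \neq 0$ \emph{nondegenerate} over a field $k \subseteq \overline{\Q}$ if neither $\alpha$ nor any quotient of two distinct $k$-conjugates of $\alpha$ is a root of unity. When $k$ is not mentioned, we mean $k=\Q$. Every Mahler measure greater than $1$ is the measure of a nondegenerate number (Lemma \ref{lem:reduction}). For a finite group $G$, let $\alt(G)$ be the largest $d \geq 5$ for which $A_d$ is a composition factor of $G$, with $\alt(G)=1$ if there is no such $d$. We write $\alt(\alpha)$ for this invariant of the Galois group of $\alpha$ over $\Q$.

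\begin{theorem}\label{thm:general-intro}
	For every $\epsilon>0$, there is an effective constant $c(\epsilon)>0$ with the following property. If $k$ is a subfield of $\Qab$, and $\alpha$ is nondegenerate of degree $n$ over $k$, then
	\[
		h(\alpha) \geq \frac{c(\epsilon)}{n^{\epsilon} \cdot \alt(\alpha)}.
	\]
\end{theorem}

No condition is placed on the other composition factors, which may for instance be classical groups of unbounded rank. The dependence on $\alt(\alpha)$ cannot be improved.

\begin{example}
	Let $d \geq 5$ and let $\theta_1,\dots,\theta_d$ be the roots of $x^d-x-1$, whose Galois group is $S_d$ \cite{Osada}. Landau's inequality gives $h(\theta_i) \leq (\log \sqrt{3})/d$. The product of the $\theta_i$ is $\pm 1$, so their images in $\overline{\Q}^\times \otimes \Q$ span the standard representation of $S_d$. For $1 \leq j < d/2$, the number $\alpha = \theta_1 \cdots \theta_j$ is therefore nondegenerate of degree $\binom{d}{j}$, and it satisfies $h(\alpha) < j/d = j/\alt(\alpha)$.
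\end{example}

We record two consequences. The second says that Mahler measures, and not just heights in bounded degree, have a Northcott property once $\alt(\alpha)$ is bounded.

\begin{corollary}\label{cor:dobrowolski}
	Let $A \geq 16$.
	\begin{enumerate}[i)]
		\item If $\alt(\alpha) \leq A$ and $M(\alpha)>1$, then $\log M(\alpha) \gg (\log\log A/\log A)^3$, with an absolute implied constant.
		\item For every $X$, the set $\{M(\alpha) : \alt(\alpha) \leq A\}$ has only finitely many elements below $X$. In particular, only finitely many Pisot or Salem numbers below $X$ are solvable by radicals.
	\end{enumerate}
\end{corollary}

When the measure is smaller than about $\exp(\sqrt{n})$, we can also locate the alternating group and identify its action.

\begin{theorem}\label{thm:structure-intro}
	Let $0<\epsilon<1/2$. Let $\alpha$ be nondegenerate of degree $n \geq n_0(\epsilon)$, and suppose that $\log M(\alpha) \leq n^{1/2-\epsilon}$. Then there are fields $F \subset E \subseteq \Q(\alpha)$ with $[\Q(\alpha):E] \leq 2$ such that the normal closure of $E/F$ has Galois group $A_m$ or $S_m$, where $m=[E:F]$, and
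	\[
		[F:\Q] \ll_\epsilon \min\left\{ n^\epsilon \log M(\alpha),\ (\log n)^{36} (\log M(\alpha))^2 \right\}.
	\]
\end{theorem}

The case $j=2$ of the example above shows that the exponent $1/2$ is best possible. We do not prove Lehmer's conjecture in general. Theorem \ref{thm:structure-intro} reduces it to numbers for which $\Q(\alpha)$, or a subfield of index $2$, is an $A_m$- or $S_m$-extension of a field of degree $O((\log n)^{36})$.

A polynomial $f$ of degree $n$ with coefficients bounded by $H$ has Mahler measure $M(f) \leq \sqrt{n+1}\,H$, so the hypothesis on the measure is a mild one. It is known that random polynomials with suitably bounded coefficients have Galois group $A_n$ or $S_n$ with high probability \cite{BarySorokerKozma}. The next statement involves no randomness.

\begin{corollary}\label{cor:polynomials}
	Let $0<\epsilon<1/2$, and let $f \in \mathbb{Z}[x]$ be irreducible of degree $n \geq n_0(\epsilon)$ and not of the form $ax^n+b$. Then $\mathrm{Gal}(f)$ is $A_n$ or $S_n$ in each of the following cases:
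	\begin{enumerate}[i)]
		\item $\mathrm{Gal}(f)$ is primitive and $\log M(f) \leq n^{1/2-\epsilon}$;
		\item $n$ is prime and $\log M(f) \leq n^{1-\epsilon}$.
	\end{enumerate}
\end{corollary}

The exponent in \emph{ii)} is again best possible, since $(x-1)^n-2$ has measure at most $3^n$.

Our Diophantine input is the higher-dimensional form of Dobrowolski's theorem, due to Amoroso and David \cite{AmorosoDavid}, in the versions of Amoroso--Viada \cite{AmorosoViada} and Delsinne \cite{Delsinne}. It implies that if $r$ multiplicatively independent conjugates of $\alpha$ generate a field of degree $D$, then $h(\alpha)$ is at least roughly $D^{-1/r}$. Applying it to conjugates is an idea of \cite{AmorosoDavid}, and the argument closest to ours is that of \cite{AmorosoMasser}, where independence comes from the boundedness of finite subgroups of $\mathrm{GL}_r(\Q)$. In those papers, $D$ is bounded by the degree of the normal closure. We instead choose the conjugates carefully, so that they generate a far smaller field. This leads to a question about finite linear groups, whose answer is our main new ingredient.

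\begin{theorem}\label{thm:group-intro}
	For every $\epsilon>0$, there are constants $r_0$ and $C$ with the following property. Let a finite group $G$ act linearly on a $\Q$-vector space, and let $\Omega$ be an orbit consisting of $n$ nonzero vectors. Then for some $1 \leq r \leq r_0$, there is a linearly independent $r$-tuple of elements of $\Omega$ whose $G$-orbit has size at most $(C n^\epsilon \alt(G))^r$.
\end{theorem}

We prove Theorem \ref{thm:group-intro} by passing to a primitive group in a tower for $G$ and arguing according to its socle. Lemke Oliver \cite{LemkeOliver} uses this kind of decomposition to count number fields. Here a single, suitably chosen, step of the tower is enough. The proof uses the classification of finite simple groups, except when $G$ is solvable, so Theorems \ref{thm:solvable-intro} and \ref{thm:relative-intro} do not depend on the classification.

\subsection{Organization}

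Section \ref{sec:preliminaries} collects the results on heights and finite groups that we quote, and reduces our problems to nondegenerate numbers.

In Section \ref{sec:orbits}, we convert small orbits of independent tuples into height bounds, and we set up the step of the tower in which we look for such tuples. This already gives an explicit bound for solvable groups (Theorem \ref{thm:solvable-explicit}).

In Section \ref{sec:tuples}, we construct the tuples for each type of socle and prove Theorem \ref{thm:group-intro}.

In Section \ref{sec:proofs}, we deduce the other results stated above.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Lower bounds for heights}

We use the following explicit form of Dobrowolski's theorem, proved in \cite{Voutier}.

\begin{theorem}[Voutier]\label{thm:voutier}
	If $\alpha$ has degree $n \geq 3$ and is not a root of unity, then $\log M(\alpha) > \frac14 (\log\log n/\log n)^3$.
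\end{theorem}

In degree at most $2$, every Mahler measure other than $1$ is at least $(1+\sqrt5)/2$. We also need two bounds in higher dimension. The first is \cite[Corollary 1.6]{AmorosoViada}.

\begin{theorem}[Amoroso--Viada]\label{thm:av}
	If $\alpha_1,\dots,\alpha_r$ are multiplicatively independent elements of a number field of degree $D$, then
	\[
		h(\alpha_1) \cdots h(\alpha_r) \geq D^{-1} \left(1050\, r^5 \log (3D)\right)^{-r^2(r+1)^2}.
	\]
\end{theorem}

\begin{theorem}[Delsinne]\label{thm:delsinne}
	For each $r \geq 1$, there are effective constants $c_r,\kappa_r>0$ such that if $\alpha_1,\dots,\alpha_r$ are multiplicatively independent algebraic numbers and $D=[\Qab(\alpha_1,\dots,\alpha_r):\Qab]$, then
	\[
		\max_i h(\alpha_i) \geq c_r D^{-1/r} (\log 3D)^{-\kappa_r}.
	\]
\end{theorem}
\begin{proof}
	The main theorem of \cite{Delsinne} bounds the height of a point of $\mathbb{G}_m^r$ lying in no proper torsion subvariety from below by a constant times $\omega^{-1}(\log 3\omega)^{-\kappa_r}$. Here $\omega$ is the least degree of a hypersurface over $\Qab$ through the point. Linear algebra gives $\omega \leq rD^{1/r}$, and the height of the point is at most $r \max_i h(\alpha_i)$.
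\end{proof}

\subsection{Finite groups}

Let $\mk(r)$ be the largest order of a finite subgroup of $\mathrm{GL}_r(\Q)$, with $\mk(0)=1$. By Minkowski's theorem (see \cite{Serre}), $\mk(r)$ divides $\prod_p p^{\sum_{i \geq 0}\lfloor r/(p^i(p-1))\rfloor}$. Together with Mertens' estimate, this gives
\begin{equation}\label{eqn:minkowski}
	\mk(1)=2, \qquad \mk(3)=48, \qquad \log \mk(r) \leq r \log r + O(r).
\end{equation}

The socle of a primitive permutation group is transitive, and it is a direct power $T^s$ of a simple group $T$. For nonabelian $T$, let $\mu(T)$ denote the least index of a proper subgroup of $T$.

\begin{theorem}\label{thm:primitive}
	Let $P$ be a primitive group of degree $m$ with socle $N=T^s$.
	\begin{enumerate}[i)]
		\item If $T$ is abelian, then $|N|=m$. Otherwise $m \geq \mu(T)^{s/2}$, and in particular $s \leq m$.
		\item If $P$ is solvable, then $|P| \leq m^{13/4}$.
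	\end{enumerate}
\end{theorem}
\begin{proof}
	The first claim is read off from the degrees in the O'Nan--Scott theorem \cite[Theorem 4.1A]{DixonMortimer}. The second is the theorem of P\'alfy \cite{Palfy} and Wolf \cite{Wolf}.
\end{proof}

By the classification, a nonabelian finite simple group is alternating, classical, exceptional or sporadic. The known lower bounds for their minimal degrees \cite[Theorems 5.2.2 and 5.3.9]{KleidmanLiebeck} imply the following.

\begin{lemma}\label{lem:simple}
	There is an absolute constant $C_1 \geq 1$ such that:
	\begin{enumerate}[i)]
		\item if $T$ is classical with natural module $\F_q^u$, then $q^u \leq \mu(T)^{C_1}$, and hence $|T| \leq \mu(T)^{C_1u}$;
		\item if $T$ is exceptional or sporadic, then $|T| \leq \mu(T)^{C_1}$.
	\end{enumerate}
\end{lemma}

The alternating groups that arise in our argument are sections of $G$, that is, quotients of subgroups. The next lemma compares them with composition factors.

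\begin{lemma}\label{lem:sections}
	Let $G$ be a permutation group of degree $n$. Every nonabelian simple section $T$ of $G$ has $\mu(T) \leq n$. If $A_d$ is a section of $G$ with $d \geq 5$, then $d \ll \alt(G) (\log n)^2$.
\end{lemma}
\begin{proof}
	Suppose that $K \leq G$ maps onto $T$. Stabilizing the points one at a time gives a chain of subgroups from $K$ to $1$ with successive indices at most $n$. The first of these that does not map onto $T$ has image of index at most $n$. Thus $\mu(T) \leq n$.

	A simple section $A_d$ of $G$ is a section of some composition factor $T$ of $G$. If $T$ is alternating, then $d \leq \alt(G)$. Otherwise, Lemma \ref{lem:simple} and the bound $\mu(T) \leq n$ give $\log|T| \ll (\log n)^2$, because $u \ll \log n$ in the classical case. Since $d!/2 \leq |T|$, we get $d \ll (\log n)^2$.
\end{proof}

\subsection{A reduction to nondegenerate numbers}

The following reduction goes back to Rausch \cite{Rausch}. We give the proof in order to keep track of the Galois group.

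\begin{lemma}\label{lem:reduction}
	Let $k \subseteq \overline{\Q}$ be a field, and suppose that $\alpha \neq 0$ is not a root of unity. Then there is a number $\beta$, nondegenerate over $k$, with
	\[
		[k(\beta):k]\, h(\beta) = [k(\alpha):k]\, h(\alpha)
	\]
	and $\alt(\beta) \leq \alt(\alpha)$. If $\alpha$ is solvable by radicals, then so is $\beta$.
\end{lemma}
\begin{proof}
	Choose $j \geq 1$ so that $F=k(\alpha^j)$ has the least possible degree over $k$. Then $F = k(\alpha^{ij}) \subseteq k(\alpha^i)$ for every $i \geq 1$. Let $e=[k(\alpha):F]$, and let $\beta$ be the norm of $\alpha$ from $k(\alpha)$ to $F$. Each $F$-conjugate of $\alpha$ is $\alpha$ times a root of unity, so $\beta=\zeta\alpha^e$ for a root of unity $\zeta$. In particular $h(\beta)=e\,h(\alpha)>0$.

	For every $i \geq 1$, some positive power of $\beta^i$ is a positive power of $\alpha$, so $k(\beta^i)=F$. This gives the displayed identity. It also shows that two $k$-embeddings of $F$ that agree on a power of $\beta$ are equal, so $\beta$ is nondegenerate. Finally, $\beta \in \Q(\zeta,\alpha)$, so each nonabelian composition factor of the Galois group of $\beta$ is one for $\alpha$.
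\end{proof}

\section{Height bounds via orbits of tuples}\label{sec:orbits}

\subsection{From orbits to heights}\label{subsec:dictionary}

Let $k \subseteq \Qab$, and let $\alpha$ be nondegenerate of degree $n$ over $k$. Let $L$ be the normal closure of $k(\alpha)/k$, and put $G=\mathrm{Gal}(L/k)$. Then $G$ acts linearly on the $\Q$-vector space $L^\times \otimes \Q$. Nondegeneracy says that the $k$-conjugates of $\alpha$ have distinct nonzero images in this space, so we may identify them with a $G$-orbit $\Omega$ of $n$ nonzero vectors.

A tuple of conjugates is multiplicatively independent exactly when it is linearly independent in $\Omega$. The degree over $k$ of the field that it generates is the size of its $G$-orbit. Since $k/\Q$ is Galois, $G$ is a quotient of a normal subgroup of the Galois group of $\alpha$ over $\Q$, and so $\alt(G) \leq \alt(\alpha)$.

\begin{lemma}\label{lem:orbit-to-height}
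	Suppose that $\Omega$ contains a linearly independent $r$-tuple whose $G$-orbit has size at most $Z^r$. Then $h(\alpha) \gg_{r,\epsilon} n^{-\epsilon} Z^{-1}$ for every $\epsilon>0$.
\end{lemma}
\begin{proof}
	Apply Theorem \ref{thm:delsinne} to the tuple. Its entries all have height $h(\alpha)$, and $D \leq \min\{Z^r,n^r\}$.
\end{proof}

\subsection{Primitive layers}\label{subsec:layers}

In this subsection, $G$ is any finite group acting linearly on a $\Q$-vector space, and $\Omega=Gv$ is an orbit of $n$ nonzero vectors. Our basic source of linear independence is the following.

\begin{lemma}\label{lem:rank}
	Suppose that a subgroup of $G$ preserves a set $\Sigma \subseteq \Omega$ and induces more than $\mk(r-1)$ permutations of it. Then $\Sigma$ contains $r$ linearly independent vectors.
\end{lemma}
\begin{proof}
	The induced permutation group acts faithfully on the span of $\Sigma$.
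\end{proof}

\begin{definition}\label{def:layer}
	Let $1 \leq b<n$. Choose an unrefinable chain of subgroups
	\[
		\mathrm{Stab}_G(v) = H_0 < H_1 < \dots < H_t = G,
	\]
	and let $i$ be least with $[H_i:H_0]>b$. Put $H=H_i$, $\Delta=Hv$ and $B=H_{i-1}v$. Let $\mathcal{B}$ be the partition of $\Delta$ into the $H$-translates of $B$, let $m=|\mathcal{B}|$, and let $P$ be the permutation group induced by $H$ on $\mathcal{B}$. We call these data a \emph{$b$-layer} of $\Omega$.
\end{definition}

Since $H_{i-1}$ is maximal in $H$, the group $P$ is primitive of degree $m$. By construction,
\begin{equation}\label{eqn:layer}
	|B| \leq b < |\Delta| \qquad \text{and} \qquad n = [G:H]\cdot m \cdot |B|.
\end{equation}
Thus $\Delta$ is large enough to contain many independent vectors, while the kernel of the action on $\mathcal{B}$, which may be enormous, has only short orbits on $\Delta$. To bound the orbit of a tuple we therefore need only work in $P$, where we use centralizers.

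\begin{lemma}\label{lem:centralizer}
	Fix a $b$-layer of $\Omega$, and let $r \geq 1$.
	\begin{enumerate}[i)]
		\item Every $r$-tuple from $\Delta$ has $G$-orbit of size at most $(n/m) |P| b^r$. If $b \geq \mk(r-1)$, then some such tuple is linearly independent.
		\item Let $S \leq P$, let $\mathcal{O}$ be an orbit of $S$ on $\mathcal{B}$, and let $\Sigma$ be the union of the blocks in $\mathcal{O}$. Every $r$-tuple from $\Sigma$ has $G$-orbit of size at most $n\,[P:C_P(S)]\, b^r$. If $S$ induces more than $\mk(r-1)$ permutations of $\mathcal{O}$, then some such tuple is linearly independent.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Suppose that $K \leq H$ preserves each block containing an entry of a given $r$-tuple. The $K$-orbit of the tuple has size at most $b^r$, so its $G$-orbit has size at most $[G:K]b^r$.

	For \emph{i)}, take $K$ to be the kernel of $H \to P$, which has index at most $(n/m)|P|$ by \eqref{eqn:layer}. The group $H$ is transitive on $\Delta$ and $|\Delta|>b$, so the second claim follows from Lemma \ref{lem:rank}.

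	For \emph{ii)}, observe that an element of $C_P(S)$ that fixes one point of $\mathcal{O}$ fixes all of them. The pointwise stabilizer of $\mathcal{O}$ therefore has index at most $m[P:C_P(S)]$ in $P$. Its preimage $K$ in $H$ has index at most $n[P:C_P(S)]$ in $G$. For the second claim, apply Lemma \ref{lem:rank} to the preimage of $S$ in $H$, which induces at least as many permutations of $\Sigma$ as $S$ does of $\mathcal{O}$.
\end{proof}

\subsection{An initial bound for solvable groups}

For solvable groups, the first part of Lemma \ref{lem:centralizer} is all that we need.

\begin{theorem}\label{thm:solvable-explicit}
	Let $r \geq 1$ and $b=\mk(r-1)$. If $\alpha$ is nondegenerate of degree $n>b$ over $\Q$ and is solvable by radicals, then
	\[
		h(\alpha) \geq b^{-1} n^{-\frac{13}{4r}} \left( 1050\, r^5 \log(3 n^{13/4} b^r) \right)^{-r(r+1)^2}.
	\]
\end{theorem}
\begin{proof}
	Take a $b$-layer of the orbit $\Omega$ from \S\ref{subsec:dictionary}. The group $P$ is solvable, so $(n/m)|P| \leq n^{13/4}$ by Theorem \ref{thm:primitive}. By Lemma \ref{lem:centralizer}, some $r$ multiplicatively independent conjugates of $\alpha$ generate a field of degree at most $n^{13/4}b^r$. Now apply Theorem \ref{thm:av} and take $r$-th roots.
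\end{proof}

\begin{remark}
	For large $n$, the choice $r=\lceil(\log n/\log\log n)^{1/4}\rceil$ gives
	\[
		h(\alpha) \geq \exp\left(-C (\log n)^{3/4}(\log\log n)^{1/4}\right)
	\]
	with an absolute constant $C$.
\end{remark}

\section{Linearly independent tuples with small orbits}\label{sec:tuples}

In this section, we prove Theorem \ref{thm:group-intro} in the following more precise form.

\begin{notation}
	We keep the setting of \S\ref{subsec:layers}. Given a layer, we write $N = T^s$ for the socle of $P$, and we identify $T$ with one of its factors. We put $d(P)=d$ if $T \simeq A_d$ with $d \geq 5$, and $d(P)=1$ otherwise. If $T$ is nonabelian, then $s \leq n$ and $\mu(T) \leq n$, by Theorem \ref{thm:primitive} and Lemma \ref{lem:sections}. In that case $P$ permutes the $s$ factors of $N$, so $[P:N_P(T)] \leq n$.
\end{notation}

\begin{proposition}\label{prop:tuples}
	For every $\epsilon>0$, there are constants $b$, $r_0$ and $C$ with the following property. Suppose that $n>b$, and fix a $b$-layer of $\Omega$. Then for some $1 \leq r \leq r_0$, there is a linearly independent $r$-tuple from $\Omega$ whose $G$-orbit has size at most $(Cn^\epsilon d(P))^r$.
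\end{proposition}

In view of Lemma \ref{lem:centralizer}, we want a subgroup $S \leq P$ that has a large centralizer but moves a block through a space of large dimension. We find one separately for alternating socles, classical socles of large dimension, and socles of polynomial order. In Lemmas \ref{lem:alternating}, \ref{lem:classical} and \ref{lem:small-socle}, the value of $b$ and the $b$-layer are arbitrary, and the integers provided do not depend on them.

\subsection{Alternating socles}

\begin{lemma}\label{lem:alternating}
	For every $\epsilon>0$, there are positive integers $r$ and $d_0$ such that if $T \simeq A_d$ with $d \geq d_0$, then some linearly independent $r$-tuple from $\Omega$ has $G$-orbit of size at most $(b\,n^\epsilon d)^r$.
\end{lemma}
\begin{proof}
	Put $r=\lceil (\ell+2)/(1+\epsilon) \rceil$, where $\ell \geq 7$ is an integer. By \eqref{eqn:minkowski} and Stirling's formula, we may take $\ell$ so large in terms of $\epsilon$ that $r \leq \ell$ and $\mk(r-1) < \ell!/2$. Let $d_0=\ell$.

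	Let $S \leq T$ be the alternating group on the first $\ell$ letters. The group $N_P(T)$ acts on $T$ through $\mathrm{Aut}(A_d)=S_d$, and the permutations fixing these $\ell$ letters centralize $S$. Hence $[P:C_P(S)] \leq n d^\ell$. Since $S$ is simple, it acts faithfully on any of its nontrivial orbits on $\mathcal{B}$. Lemma \ref{lem:centralizer} therefore gives an independent $r$-tuple with orbit of size at most $n^2 d^\ell b^r$. As $d=\mu(T) \leq n$, this is at most
	\[
		n^{2+\ell-r} d^r b^r \leq (b\, n^\epsilon d)^r. \qedhere
	\]
\end{proof}

\subsection{Classical socles}

Here we use a special linear group of bounded dimension $\ell$. The logarithm of its order is quadratic in $\ell$, while the index of its centralizer is only $n^{O(\ell)}$.

\begin{lemma}\label{lem:classical}
	For every $\epsilon>0$, there are positive integers $r$ and $u_0$ such that if $T$ is classical with natural module $\F_q^u$ and $u \geq u_0$, then some linearly independent $r$-tuple from $\Omega$ has $G$-orbit of size at most $(b\,n^\epsilon)^r$.
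\end{lemma}
\begin{proof}
	Put $r=\lceil 13C_1\ell/\epsilon \rceil$, with $C_1$ as in Lemma \ref{lem:simple}. By \eqref{eqn:minkowski}, we may take $\ell \geq 3$ so large that $\mk(r-1)<2^{\ell(\ell-1)/2}$. We have $|\mathrm{Out}(T)| \ll u \log q$ \cite[\S 2.1]{KleidmanLiebeck}, so we may choose $u_0 \geq 2\ell+3$ such that $|\mathrm{Out}(T)| \leq q^u$ whenever $u \geq u_0$.

	Let $p$ be the characteristic of $\F_q$. If $T$ is symplectic, unitary or orthogonal, its form has Witt index at least $\ell$. Choose totally singular subspaces $U$ and $U'$ of dimension $\ell$ with dual bases. Let $g \in \mathrm{SL}_\ell(\F_p)$ act by $g$ on $U$, by the inverse transpose of $g$ on $U'$, and trivially on $(U \oplus U')^\perp$. If $T$ is linear, let $g$ act on the first $\ell$ coordinates and fix the others. In each case, this embeds $\mathrm{SL}_\ell(\F_p)$ in the isometry group of $\F_q^u$, which for linear $T$ means $\mathrm{GL}_u(\F_q)$. The image is perfect, so it lies in the derived subgroup, and it contains no scalar other than $1$. We thus obtain a subgroup $S \simeq \mathrm{SL}_\ell(\F_p)$ of $T$.

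	The group $S$ is generated by $2\ell-2$ elementary matrices. Each acts on $\F_q^u$ by a matrix $x$ with $\mathrm{rank}(x-1) \leq 2$, and there are at most $q^{4u}$ such matrices. Each generator therefore has at most $q^{4u}$ conjugates under $T$, and at most
	\[
		[P:N_P(T)] \cdot |\mathrm{Out}(T)| \cdot q^{4u} \leq n q^{5u} \leq n^{6C_1}
	\]
	conjugates under $P$. It follows that $[P:C_P(S)] \leq n^{12C_1\ell}$.

	On a nontrivial orbit in $\mathcal{B}$, the group $S$ induces at least $|\mathrm{PSL}_\ell(\F_p)| \geq 2^{\ell(\ell-1)/2}$ permutations. Lemma \ref{lem:centralizer} now gives an independent $r$-tuple with orbit of size at most $n^{13C_1\ell} b^r \leq (b\,n^\epsilon)^r$.
\end{proof}

\subsection{Socles of polynomial order}

If $N$ is elementary abelian of exponent $2$, then $\ell$ elements of $N$ generate a group of order at most $2^\ell$, and Lemma \ref{lem:rank} is too weak. We show directly that $\ell$ suitable elements move $v$ through a space of exponential dimension. The proof uses the random subproducts of Erd\H{o}s and R\'enyi \cite{ErdosRenyi}.

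\begin{lemma}\label{lem:growth}
	Let $Y \leq G$, and suppose that $Yv$ spans a space of dimension $R \geq 2^\ell$. Then there are $g_1,\dots,g_\ell \in Y$ such that the orbit of $v$ under $\langle g_1,\dots,g_\ell \rangle$ spans a space of dimension at least $2^{\ell-1}$.
\end{lemma}
\begin{proof}
	Let $W$ be the span of $Yv$, with scalars extended to $\mathbb{R}$, and write $\mathbb{E}_g$ for the average over $g \in Y$. The quadratic form $\lambda \mapsto \mathbb{E}_g\, \lambda(gv)^2$ on $W^*$ is positive definite and $Y$-invariant. Give $W$ the dual inner product. This is $Y$-invariant and satisfies
	\[
		\mathbb{E}_g \langle gv,w \rangle^2 = \langle w,w \rangle \qquad \text{for all } w \in W.
	\]
	Summing over an orthonormal basis gives $\langle v,v \rangle=R$. Taking $w=v$ then gives $\mathbb{E}_g \langle gv,v \rangle^2=R$.

	Choose $g_1,\dots,g_\ell \in Y$ independently and uniformly. For $I \subseteq \{1,\dots,\ell\}$, let $g_I$ be the product of the $g_i$ with $i \in I$, in increasing order. Let $\Gamma$ be the Gram matrix of the $2^\ell$ vectors $g_Iv$, so that $\mathrm{tr}\,\Gamma=2^\ell R$. If $I \neq J$, some $g_i$ occurs exactly once in $g_J^{-1}g_I$, so this element is uniformly distributed in $Y$. The expectation of $\mathrm{tr}\,\Gamma^2 = \sum_{I,J} \langle g_Iv,g_Jv \rangle^2$ is therefore at most
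	\[
		2^\ell R^2 + 4^\ell R \leq 2^{\ell+1}R^2.
	\]
	Fix $g_1,\dots,g_\ell$ for which $\mathrm{tr}\,\Gamma^2$ satisfies this bound. Applying the Cauchy--Schwarz inequality to the nonzero eigenvalues of $\Gamma$ gives $\mathrm{rank}\,\Gamma \geq (\mathrm{tr}\,\Gamma)^2/\mathrm{tr}\,\Gamma^2 \geq 2^{\ell-1}$.
\end{proof}

\begin{lemma}\label{lem:small-socle}
	For every $\epsilon>0$ and $A \geq 1$, there are positive integers $r$ and $m_0$ such that if $|N| \leq m^A$ and $m>m_0$, then some linearly independent $r$-tuple from $\Omega$ has $G$-orbit of size at most $(b\,n^\epsilon)^r$.
\end{lemma}
\begin{proof}
	Choose $\ell \geq 1$ so that $r:=2^{\ell-1} \geq (A\ell+1)/\epsilon$, and put $m_0=\mk(2^\ell-1)$. Let $Y$ be the preimage of $N$ in $H$. Since $N$ is transitive on $\mathcal{B}$, the orbit $Yv$ has at least $m$ elements. By Lemma \ref{lem:rank}, it spans a space of dimension at least $2^\ell$.

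	Let $g_1,\dots,g_\ell$ be as in Lemma \ref{lem:growth}. Let $S \leq N$ be generated by their images, and let $\mathcal{O}$ be the $S$-orbit of $B$. The union of the blocks in $\mathcal{O}$ contains $\langle g_1,\dots,g_\ell \rangle v$, and hence contains $r$ independent vectors. As $N$ is normal in $P$, each generator of $S$ has at most $|N|$ conjugates, so $[P:C_P(S)] \leq n^{A\ell}$. By Lemma \ref{lem:centralizer}, the orbit of our tuple has size at most $n^{A\ell+1}b^r \leq (b\,n^\epsilon)^r$.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:tuples} and Theorem \ref{thm:group-intro}}

\begin{proof}[Proof of Proposition \ref{prop:tuples}]
	Put $r_1=\lceil 1/\epsilon \rceil$ and $b=\mk(r_1-1)$. Let $d_0$ and $u_0$ be as in Lemmas \ref{lem:alternating} and \ref{lem:classical}. Those lemmas give the result if $T$ is alternating of degree at least $d_0$ or classical of dimension at least $u_0$.

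	Put $A=2\max\{d_0,C_1u_0\}$. Every other nonabelian $T$ satisfies $|T| \leq \mu(T)^{A/2}$, by Lemma \ref{lem:simple} and the inequality $d! \leq d^d$. By Theorem \ref{thm:primitive}, we therefore have $|N| \leq m^A$ in all remaining cases, including the abelian one. Lemma \ref{lem:small-socle} gives the result if $m>m_0$.

	Finally, suppose that $m \leq m_0$. The first part of Lemma \ref{lem:centralizer} gives an independent $r_1$-tuple with orbit of size at most $n \cdot m_0! \cdot b^{r_1} \leq (m_0!\, b\, n^\epsilon)^{r_1}$. Thus we may take $C=m_0!\,b$, and let $r_0$ be the largest of the four values of $r$ that occurred.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group-intro}]
	Passing to a quotient does not increase $\alt(G)$, so we may assume that $G$ acts faithfully on $\Omega$. Apply Proposition \ref{prop:tuples} with $\epsilon/2$ in place of $\epsilon$. If $n \leq b$, a single vector has orbit of size at most $b$, which suffices. If $n>b$, then $T$ is a section of $G$, so Lemma \ref{lem:sections} gives $d(P) \ll_\epsilon n^{\epsilon/2}\alt(G)$. The theorem follows.
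\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:solvable-intro}: Solvable numbers}

By Lemma \ref{lem:reduction}, we may assume that $\alpha$ is nondegenerate. We may also assume that its degree $n$ is at least $3$. Put $x=\log n$. If $x \leq 14000$, then Theorem \ref{thm:voutier} gives
\[
	\log M(\alpha) > \frac14 \left( \frac{\log 14000}{14000} \right)^3 > 7 \cdot 10^{-11}.
\]
If $x>14000$, we apply Theorem \ref{thm:solvable-explicit} with $r=4$ and $b=48$. Since $\log(3 \cdot 48^4)<17$, we obtain
\[
	\log\log M(\alpha) = \log(n\, h(\alpha)) \geq \frac{3x}{16} - \log 48 - 100 \log\left(1075200\left(\tfrac{13}{4}x+17\right)\right).
\]
The right-hand side exceeds $150$ at $x=14000$ and is increasing beyond that point. Hence $\log M(\alpha)>1$ in this case. \qed

\subsection{Proof of Theorem \ref{thm:general-intro}: The general bound}

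Apply Theorem \ref{thm:group-intro} and Lemma \ref{lem:orbit-to-height}, both with $\epsilon/2$, to the orbit $\Omega$ from \S\ref{subsec:dictionary}. This gives $h(\alpha) \gg_\epsilon n^{-\epsilon}/\alt(G)$, and we have seen that $\alt(G) \leq \alt(\alpha)$. All the constants involved are effective. \qed

\subsection{Proof of Theorem \ref{thm:relative-intro}: The relative conjecture}

Let $\beta$ be given by Lemma \ref{lem:reduction} with $k=\Qab$, and let $n$ be its degree over $\Qab$. Then $\alt(\beta)=1$, so Theorem \ref{thm:general-intro} with $\epsilon=1$ gives
\[
	[\Qab(\alpha):\Qab]\, h(\alpha) = n\, h(\beta) \geq c(1).
\]
Only abelian socles occur in Section \ref{sec:tuples} when $G$ is solvable, so the classification is not needed here. \qed

\subsection{Proof of Corollary \ref{cor:dobrowolski}: Bounded alternating factors}

By Lemma \ref{lem:reduction}, it suffices to consider nondegenerate $\alpha$. If $\alpha$ has degree $n$, then Theorem \ref{thm:general-intro} with $\epsilon=1/2$ gives
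\begin{equation}\label{eqn:sqrt}
	\log M(\alpha) \gg \sqrt{n}/A.
\end{equation}
For $n \geq A^2$, this proves \emph{i)}. For $n<A^2$, claim \emph{i)} follows from Theorem \ref{thm:voutier} and the comment after it.

If $M(\alpha) \leq X$, then \eqref{eqn:sqrt} bounds $n$ in terms of $A$ and $X$. Only finitely many algebraic numbers have bounded degree and measure, so the first claim of \emph{ii)} follows. The second holds because a Pisot or Salem number equals its own Mahler measure. \qed

\subsection{Proof of Theorem \ref{thm:structure-intro}: Numbers of small measure}

The hypothesis says that $h(\alpha) \leq n^{-1/2-\epsilon}$. Put $\eta=\epsilon/5$, and apply Proposition \ref{prop:tuples} with $\eta$ in place of $\epsilon$ to the orbit $\Omega$ from \S\ref{subsec:dictionary}. Write $d=d(P)$. Implied constants may depend on $\epsilon$, and $n$ is large. Lemma \ref{lem:orbit-to-height} gives
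\begin{equation}\label{eqn:d-large}
	d \gg n^{-2\eta}/h(\alpha) \geq n^{1/2+3\eta}.
\end{equation}
Thus $N \simeq A_d^s$, with $d \geq 9$ and $\binom{d}{2}>n$.

We first identify $P$. Each factor of $N$ is normal in the transitive group $N$, so its orbits on $\mathcal{B}$ all have the same size, which exceeds $1$. For $d \geq 9$, the only nontrivial transitive action of $A_d$ of degree less than $\binom{d}{2}$ is the natural one \cite[Theorem 5.2A]{DixonMortimer}. Hence every factor acts naturally on each of its orbits.

Suppose that $N$ has a second factor $T'$. Then $T'$ permutes the orbits of $T$. If it preserved one of them, it would act trivially there, since $A_d$ has trivial centralizer in $S_d$. But $T'$ has no fixed points. So $T$ has at least $\mu(T')=d$ orbits, and $m \geq d^2>n$, which is impossible. We conclude that $s=1$ and $m=d$, and that $P$ is $A_m$ or $S_m$.

We next bound $|B|$. If $B$ contained two independent vectors, the orbit of this pair would have size at most $nb$. Lemma \ref{lem:orbit-to-height} would then give $h(\alpha) \gg n^{-1/2-\eta}$, contrary to our hypothesis. As $B$ is the orbit of a subgroup, Lemma \ref{lem:rank} gives $|B| \leq \mk(1)=2$.

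Let $E$ and $F$ be the fixed fields of the groups $H_{i-1}$ and $H$ in Definition \ref{def:layer}. Then $[\Q(\alpha):E]=|B| \leq 2$ and $[E:F]=m$, and the normal closure of $E/F$ has Galois group $P$. By \eqref{eqn:layer} and \eqref{eqn:d-large},
\[
	[F:\Q] \leq n/d \ll n^{2\eta} \log M(\alpha).
\]
Finally, $|\Delta|>2$, so $\Delta$ contains two independent vectors. The orbit of this pair has size at most $n|\Delta| = n^2/[F:\Q]$. Theorem \ref{thm:av} with $r=2$ now gives $h(\alpha)^2 \gg [F:\Q]\, n^{-2} (\log n)^{-36}$, which is the other bound on $[F:\Q]$. \qed

\subsection{Proof of Corollary \ref{cor:polynomials}: Polynomials with small coefficients}

In both cases, $G=\mathrm{Gal}(f)$ is primitive. Let $\alpha$ be a root of $f$, and assume that $n \geq 3$.

We claim that $\alpha$ is nondegenerate. Call two roots of $f$ equivalent if their quotient is a root of unity. This relation is $G$-invariant. If $\alpha$ were degenerate, primitivity would make all the roots equivalent, and their product would be a rational number of the form $\zeta\alpha^n$, with $\zeta \in \Q(\alpha)$ a root of unity. If $\zeta=\pm1$, then $f$ is a binomial. Otherwise $\Q(\alpha)$ contains a quadratic field, contradicting primitivity. This proves the claim.

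In case \emph{i)}, apply Theorem \ref{thm:structure-intro}. The only subfields of $\Q(\alpha)$ are $\Q$ and itself, so $F=\Q$ and $E=\Q(\alpha)$, as required.

In case \emph{ii)}, Theorem \ref{thm:general-intro} with $\epsilon/2$ shows that $\alt(G)>1$ once $n$ is large. A nontrivial normal subgroup of a transitive group of prime degree is transitive. Hence each factor of the socle $N$ of $G$ has order divisible by $n$, and since $n^2 \nmid |G|$, the group $N$ is simple. By the Frattini argument, $G/N$ is a section of the normalizer in $S_n$ of a subgroup of order $n$, and so is solvable. It follows that $N \simeq A_d$ for some $d$. As $n$ divides $d!$, we have $d \geq n$, and therefore $G \supseteq A_n$. \qed

\end{document}
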